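\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{exam}[prop]{Example}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bG}{\mathbb G}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\rH}{\mathrm H}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SB}{SB}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\trdeg}{trdeg}

\title[Exactly one stably rational fiber]{Families of threefolds with exactly one stably rational fiber}
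\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a family of smooth Fano threefolds over a curve in which one fiber is stably rational and no two fibers are stably birational. Without the Fano condition, the base can have any dimension.
\end{abstract}

\maketitle

\section{Introduction}

In a smooth projective family of complex varieties, the stably rational fibers lie over a countable union of closed subsets of the base \cite{NS}, \cite{KT}. This locus can be nonempty without being the whole base. For fourfolds this was shown in \cite{HPT}. For threefolds it is the main theorem of Hassett, Kresch, and Tschinkel \cite{HKT}, who deformed stably rational conic bundles coming from \cite{BCTSSD}. Cubic threefolds now give another example: the very general one is not stably rational, by Engel, de Gaay Fortman, and Schreieder \cite{EGFS}, while some smooth ones are, by Tschinkel and Zhang \cite{TZ}. The variation of the stable birational type itself was studied by Shinder \cite{Shinder} and Schreieder \cite{SchVar}. Recently Voisin \cite{Voisin26} proved that a very general cubic threefold is stably birational to no other smooth cubic threefold, with similar results for several other Fano families.

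These statements concern very general fibers. When the base is a curve, they leave countably many fibers undecided. Here we give families with no exceptions at all.

\begin{theo}
\label{theo:fano}
There are a Zariski open subset $B\subset\bA^1_{\bC}$ containing $0$ and a smooth projective family $\cV\to B$ of Fano threefolds with the following properties:
\begin{itemize}
\item[(i)] $\cV_0$ is stably rational;
\item[(ii)] $\cV_b$ and $\cV_{b'}$ are not stably birational, for all $b\ne b'$ in $B(\bC)$.
\end{itemize}
In particular, $\cV_b$ is stably rational if and only if $b=0$.
\end{theo}

The fibers have Picard rank two and degree $14$; they belong to family No.~2-8 of Mori and Mukai \cite{MM}. If the fibers are not required to be Fano, there is no restriction on the dimension of the base.

\begin{theo}
\label{theo:any}
For every $n\ge1$ there are a Zariski open subset $B\subset\bA^n_{\bC}$ containing $0$ and a smooth projective family $\cV\to B$ of unirational threefolds satisfying \textup{(i)} and \textup{(ii)}.
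\end{theo}

\begin{coro}
\label{coro:closed}
Let $Z$ be a nonempty closed subset of an affine complex variety $T$. Over some Zariski open neighborhood of $Z$ in $T$ there is a smooth projective family of threefolds whose stably rational fibers are exactly those over $Z$.
\end{coro}

We start from a family with many parameters, containing a member that is stably rational by the theorem of \cite{TZ} on quartic del Pezzo surfaces. We show that the pairs of stably birational members have large codimension, and then restrict to a very general quadratic slice through the stably rational member. The codimension bound comes from the specialization method, introduced by Voisin \cite{Voisin15} and used here in the form given by Nicaise and Shinder \cite{NS}. Its application to pairs of fibers goes back to \cite{Shinder} and Voisin's appendix there. A single degeneration says nothing about a subvariety of the parameter space whose closure misses it. We therefore use a \emph{complete} family of mutually birational degenerations, placed at infinity, which no subvariety of small codimension can avoid. For Theorem~\ref{theo:fano} these are the projections of a fixed cubic threefold from the points of a line on it. For Theorem~\ref{theo:any} they are models of a fixed threefold of Artin--Mumford type.

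Section~\ref{sect:recall} collects the results we use. Section~\ref{sect:analysis} contains a specialization lemma for threefolds and the slicing argument. The two families are constructed in Section~\ref{sect:construct}, and the codimension bounds are proved in Section~\ref{sect:degen}. We deduce the theorems in Section~\ref{sect:proof}, where we also write down a family over $\bQ(\pi)$ with a single stably rational fiber. Section~\ref{sect:limit} gives a partial result over $\bQ$ and says what remains unproved.

\section{Recollections on stable rationality and specialization}
\label{sect:recall}

Unless stated otherwise, varieties are complex, points of parameter spaces are complex points, and families have connected fibers. We write $X\approx X'$ when $X$ and $X'$ are stably birational, and $[X]$ for the class of $X$. The set of such classes over a field $K$ is denoted by $\SB_K$.

\subsection{Stably rational surfaces}

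\begin{theo}[{\cite[Cor.~4.3]{TZ}}]
\label{theo:TZ}
Let $S$ be a quartic del Pezzo surface over a field $K$ of characteristic zero. If $S(K)\neq\emptyset$ and $\rH^1(K',\Pic(\bar S))=0$ for every finite extension $K'/K$, then $S$ is stably rational over $K$.
\end{theo}

Surfaces of the following shape occur in the construction of stably rational cubics in \cite[Sect.~5]{TZ}. We check the hypotheses in the generality that we need.

\begin{prop}
\label{prop:surface}
Let $K$ be a field containing $\bC$, and let $q,h,\lambda\in K$ satisfy $\lambda q(h^2-4q^3)\ne0$. Then the surface
\begin{equation}
\label{eqn:surface}
w^2-(x^2-4q)v^2=\lambda(x^3-3qx-h)
\end{equation}
is stably rational over $K$.
\end{prop}

\begin{proof}
Substituting $w=2u+xv$ and homogenizing, we obtain the cubic surface
$$
4(yu^2+xuv+qyv^2)=\lambda(x^3-3qxy^2-hy^3).
$$
It contains the line $x=y=0$ and is smooth along it, since $q\ne0$. Projection from the line is a conic bundle with discriminant
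$$
(x^2-4qy^2)(x^3-3qxy^2-hy^3).
$$
This form is squarefree by hypothesis, so the cubic surface is smooth. Contracting the line gives a quartic del Pezzo surface $S$ with a $K$-point.

Let $K'/K$ be finite. As for every quartic del Pezzo surface, the group $\rH^1(K',\Pic(\bar S))$ is killed by $2$ \cite{SD}. The polynomial $x^3-3qx-h$ has a root $\theta$ in an extension $L/K'$ of degree $1$ or $3$, and
$$
x^3-3qx-h=(x-\theta)\Bigl(\bigl(\theta+\tfrac x2\bigr)^2+\tfrac34(x^2-4q)\Bigr).
$$
Since $-3$ is a square, the second factor is a norm from $L(x)(\sqrt{x^2-4q})$. Hence $S_L$ is birational to the surface $4(u^2+xuv+qv^2)=\lambda(x-\theta)$, which is rational because the equation is linear in $x$. Thus $\rH^1(L,\Pic(\bar S))=0$. By restriction and corestriction, $\rH^1(K',\Pic(\bar S))$ is also killed by $3$, so it vanishes. Theorem~\ref{theo:TZ} applies.
\end{proof}

\subsection{The stable birational volume}

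Put $\Omega=\bigcup_{r\ge1}\bC((s^{1/r}))$.

\begin{theo}[{\cite{NS}; see \cite[Cor.~3.3.5 and Sect.~4.1]{NO}}]
\label{theo:NS}
\
\begin{itemize}
\item[(a)] There is a homomorphism $\Vol\colon\bZ[\SB_\Omega]\to\bZ[\SB_\bC]$ with the following property. If $X$ has a regular projective model over some $\bC[[s^{1/r}]]$ whose special fiber is a reduced simple normal crossing divisor, then
$$
\Vol[X]=\sum_E(-1)^{\dim X-\dim E}[E].
$$
Here $E$ runs over the strata of the special fiber, that is, over the connected components of intersections of one or more of its irreducible components.
\item[(b)] For smooth projective families $\cX$ and $\cX'$ over a variety $T$, the set of $t\in T$ with $\cX_t\approx\cX'_t$ is a countable union of closed subsets.
\end{itemize}
\end{theo}

Let $(\Gamma,o)$ be a smooth pointed curve and $\cX$ a smooth projective family over a punctured neighborhood of $o$. A uniformizer at $o$ embeds $\bC(\Gamma)$ in $\Omega$, and we write $\Vol_o(\cX)=\Vol[\cX_\Omega]$. By semistable reduction \cite{KKMS} and the formula in (a), this does not depend on the uniformizer and is unchanged by pullback along a nonconstant morphism of pointed curves. It equals $[\cX_o]$ if the family extends to a smooth projective family over $o$.

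Two families whose fibers are stably birational over every point of a dense open subset of $\Gamma$ have the same volume at $o$. Indeed, let $k\subset\bC$ be a countable algebraically closed field of definition, and take a point of the open subset that is not defined over $k$. There is a $k$-isomorphism $\bC\cong\Omega$ carrying the two fibers over this point to the two geometric generic fibers.

\begin{lemm}
\label{lemm:spread}
In Theorem~\ref{theo:NS}\textup{(b)}, suppose that the families are defined over a countable algebraically closed field $k\subset\bC$, and that $\cX_t\approx\cX'_t$. Let $Z\subset T$ be the smallest closed subset defined over $k$ that contains $t$; it is irreducible of dimension $\trdeg_k k(t)$. Then $\cX_z\approx\cX'_z$ for all $z\in Z$.
\end{lemm}

\begin{proof}
Outside countably many proper closed subsets, the points of $Z$ are conjugate to $t$ under $\Aut(\bC/k)$, and so have the required property. Since $Z(\bC)$ is not a countable union of proper closed subsets, one of the closed sets in Theorem~\ref{theo:NS}(b) contains $Z$.
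\end{proof}

\subsection{Cubic threefolds}

The next result is used only for Theorem~\ref{theo:fano}.

\begin{theo}[{\cite{EGFS}, \cite[Thm.~1.3(a)]{Voisin26}}]
\label{theo:cubic}
A very general cubic threefold $Y$ is not stably rational, and every smooth cubic threefold stably birational to $Y$ is isomorphic to $Y$.
\end{theo}

\section{Analysis of stable birational types in a family}
\label{sect:analysis}

In general it is hard to control cancellation in the formula for the volume. In dimension three, Castelnuovo's criterion does this for us, whatever the singularities of the special fiber. The criterion plays a similar role in the work of de Fernex and Fusi on specialization of rationality \cite{dFF}.

\begin{lemm}
\label{lemm:survive}
Let $\cX\to\Gamma$ be a flat projective family of threefolds over a smooth curve, smooth over $\Gamma\setminus\{o\}$. Suppose that $\cX_o$ is integral, unirational, and not stably rational. Then $[\cX_o]$ has positive coefficient in $\Vol_o(\cX)$.
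\end{lemm}

\begin{proof}
After a finite base change, there is a projective birational morphism $\cX'\to\cX$ with $\cX'$ regular and $\cX'_o$ a reduced simple normal crossing divisor. The family $\cX\to\Gamma$ is smooth at the generic point of $\cX_o$, so $\cX'\to\cX$ is an isomorphism over that point. Thus some component of $\cX'_o$ contributes $+[\cX_o]$ to the volume.

Negative contributions come from points and from smooth projective surfaces. A surface stably birational to $\cX_o$ would be rationally connected, hence rational. Since $\cX_o$ is not stably rational, no negative term involves $[\cX_o]$.
\end{proof}

Let $\cX\to U$ be a smooth projective family. By a \emph{relation} we mean an irreducible closed subset $R\subset U\times U$ such that $\cX_a\approx\cX_{a'}$ for all $(a,a')\in R$.

\begin{prop}
\label{prop:slice}
Let $U\subset\bA^N$ be an open neighborhood of $0$ and $\cX\to U$ a smooth projective family, both defined over $\Qbar$. Suppose that every relation has codimension greater than $2n$ in $U\times U$. Then there is a morphism $\gamma\colon\bA^n_\bC\to\bA^N_\bC$ with $\gamma(0)=0$ such that the varieties $\cX_{\gamma(b)}$, for $b\in\gamma^{-1}(U)$, are pairwise not stably birational.
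\end{prop}

\begin{proof}
Let $M$ be an $N\times2n$ complex matrix whose entries are algebraically independent over $\bQ$. Set
$$
\mu(b)=(b_1,\dots,b_n,b_1^2,\dots,b_n^2)^{\mathsf T},\qquad \gamma(b)=M\mu(b).
$$
Suppose that $b\ne b'$ and $\cX_{\gamma(b)}\approx\cX_{\gamma(b')}$.

Assume first that $b$ and $b'$ are both nonzero. Then $\mu(b)$ and $\mu(b')$ are linearly independent: an equality $\mu(b')=c\mu(b)$ would give $c\neq0$ and $c^2=c$, so $b=b'$. Complete these two vectors to a basis by $2n-2$ standard basis vectors. The entries of $M$ then lie in the field generated by the corresponding $2n-2$ columns of $M$ and by the coordinates of $b$, $b'$, $\gamma(b)$, $\gamma(b')$. Hence
$$
\trdeg_{\bQ}\bQ(\gamma(b),\gamma(b'))\ \ge\ 2nN-(2n-2)N-2n\ =\ 2N-2n.
$$
By Lemma~\ref{lemm:spread}, the $\Qbar$-closure of $(\gamma(b),\gamma(b'))$ is a relation of codimension at most $2n$, a contradiction.

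Assume now that $b'=0$. The same count with the single vector $\mu(b)$ gives $\trdeg_\bQ\bQ(\gamma(b))\ge N-n$. The $\Qbar$-closure $Z\subset U$ of $\gamma(b)$ has codimension at most $n$, and all fibers over $Z$ are stably birational to $\cX_0$ by Lemma~\ref{lemm:spread}. Then $Z\times Z$ is a relation of codimension at most $2n$, again a contradiction.
\end{proof}

\section{Construction of the two families}
\label{sect:construct}

We will twice use the following consequence of the Jacobian criterion. A diagonal conic bundle over a smooth surface has smooth total space if its discriminant is a reduced simple normal crossing divisor and each of the three coefficients defines a smooth, possibly empty, curve.

\subsection{The Fano threefolds}
\label{subsect:fano}

Fix the quadratic form $\delta=x_1^2-x_0x_2$. Let $W\cong\bA^{25}$ be the space of pairs $(G,H)$ of forms in $x_0,x_1,x_2$, of degrees $3$ and $4$. Define a flat projective family $\cX\to W$ by
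\begin{equation}
\label{eqn:fano}
\cX_{G,H}\colon\qquad w^2=\delta v^2+2Gvz+Hz^2.
\end{equation}
Here $z,v,w$ are fiber coordinates of weights $0,1,2$ on a $\bP^2$-bundle over $\bP^2$. Every fiber is integral, because $\delta$ is not a square. Rescaling $z$ shows that
\begin{equation}
\label{eqn:scale}
\cX_{G,H}\cong\cX_{sG,s^2H}\qquad\text{for }s\in\bC^*.
\end{equation}

Forgetting $w$ presents $\cX_{G,H}$ as a double cover of the blowup $P$ of $\bP^3$ at a point, branched along an anticanonical divisor. Its anticanonical class is the pullback of the ample class $-\frac12K_P$. Thus, over the open set $U\subset W$ of smooth fibers, we have a family of Fano threefolds of type No.~2-8.

\begin{lemm}
\label{lemm:center}
There is a point $a_0\in U(\bQ)$ such that $\cX_{a_0}$ is stably rational over $\bC$.
\end{lemm}

\begin{proof}
Take $G=0$ and
$$
H=\ell(x_0,x_2)\,(4x_1^3-3x_0x_1x_2)-r(x_0,x_2),
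$$
where $\ell$ and $r$ are general binary forms over $\bQ$ of degrees $1$ and $4$. The only base point of this linear system is $(0:1:0)$. It is not on the conic $\delta=0$, and the curve $H=0$ is smooth there. By Bertini's theorem, this curve is smooth and transverse to the conic. So $\cX_{0,H}$ is smooth.

Put $x_0=z=1$, $x_2=t$, and $x=2x_1$, and rescale $v$. Then \eqref{eqn:fano} becomes \eqref{eqn:surface} over $K=\bC(t)$, with
$$
q=t,\qquad \lambda=\tfrac12\ell(1,t),\qquad h=2r(1,t)/\ell(1,t).
$$
We have $h^2\ne4q^3$, since $t$ is not a square. By Proposition~\ref{prop:surface} this surface is stably rational over $\bC(t)$, and so $\cX_{0,H}$ is stably rational over $\bC$.
\end{proof}

It is classical that projection from a point makes a cubic threefold birational to a singular quartic double solid. We need to know how the equation changes when the point moves along a line.

\begin{lemm}
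\label{lemm:line}
Let $Y$ be a smooth cubic threefold. There is a polynomial map $\xi\mapsto(G_\xi,H_\xi)$ from $\bC^2$ to $W$, with $G_\xi$ homogeneous of degree $1$ and $H_\xi$ homogeneous of degree $2$ in $\xi$, such that $\cX_{G_\xi,H_\xi}$ is birational to $Y$ for every $\xi\ne0$.
\end{lemm}

\begin{proof}
Choose a line on $Y$ with trivial normal bundle; a general line will do \cite{CG}. Take coordinates $u_0,u_1,x_0,x_1,x_2$ in which the line is $x_0=x_1=x_2=0$. The part of the equation of $Y$ that is linear in the $x_i$ has three binary quadratic forms in $u_0,u_1$ as coefficients. Triviality of the normal bundle means that these are linearly independent. After a linear change of the $x_i$, the equation is
$$
x_0u_0^2+2x_1u_0u_1+x_2u_1^2+2p_0u_0+2p_1u_1+c=0,
$$
where $p_0,p_1$ are quadratic and $c$ is cubic in $x_0,x_1,x_2$. For $\xi=(\xi_0,\xi_1)$ set
\begin{align*}
n_0&=\xi_0x_0+\xi_1x_1, & n_1&=\xi_0x_1+\xi_1x_2,\\
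\ell&=\xi_0n_0+\xi_1n_1, & p&=\xi_0p_0+\xi_1p_1,\\
G_\xi&=n_1p_0-n_0p_1, & H_\xi&=p^2-\ell c.
\end{align*}

Given $\xi\ne0$, choose $\eta\in\bC^2$ with $\xi_0\eta_1-\xi_1\eta_0=1$ and substitute $(u_0,u_1)=u\xi+v\eta$. The equation of $Y$ becomes
$$
\ell u^2+2(mv+p)u+\ell'v^2+2p'v+c=0,
$$
where $m=\eta_0n_0+\eta_1n_1$, and $\ell',p'$ are obtained from $\ell,p$ by replacing $\xi$ with $\eta$. The linear form $\ell=\xi_0^2x_0+2\xi_0\xi_1x_1+\xi_1^2x_2$ is nonzero. So the substitution $w=\ell u+mv+p$ is birational, and it yields
$$
w^2=(m^2-\ell\ell')v^2+2(mp-\ell p')v+p^2-\ell c.
$$
Since $\xi_0\eta_1-\xi_1\eta_0=1$, we have $m^2-\ell\ell'=\delta$ and $mp-\ell p'=G_\xi$. This is \eqref{eqn:fano} with $z=1$.
\end{proof}

\subsection{Conic bundles over $\bP^1\times\bP^1$}
\label{subsect:conic}

Let $(x:y)$ and $(t_0:t_1)$ be coordinates on $S=\bP^1\times\bP^1$. For a form $F$ of bidegree $(3,2m)$, consider the conic bundle
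$$
Q_F\colon\qquad (x+2y)u^2-(x-2y)v^2=Fz^2,
$$
where $u$ and $v$ have weight $(1,m)$ and $z$ has weight $(0,0)$. It is flat over $S$, and is therefore integral when $F\ne0$.

On the chart $y=t_0=1$ write $t=t_1$ and $\Delta=x^2-4$. The binary form $(x+2)u^2-(x-2)v^2$ represents $4$ and has determinant $-\Delta$. Hence $Q_F$ is birational over $S$ to
\begin{equation}
\label{eqn:symbol}
w^2-\Delta v^2=F,
\end{equation}
the conic of the quaternion symbol $(\Delta,F)$. This conic splits over the rational field $\bC(x,\sqrt\Delta,t)$, so $Q_F$ is unirational.

Fix $N\ge1$, put $m=N+1$, and set
\begin{align*}
F_0&=(t_0^{2m}+t_1^{2m})(x^3-3xy^2)-(t_0^{2m}-t_1^{2m})y^3,\\
F_\infty&=y\,t_0t_1\bigl(x^2(t_0^2+t_1^2)+8y^2t_0t_1\bigr).
\end{align*}
Identify $\bA^N$ with the space of forms $g(t_0,t_1)$ of degree $N-1$. Our second family is
\begin{equation}
\label{eqn:second}
V_g=Q_{F_0+g^2F_\infty},\qquad g\in\bA^N.
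\end{equation}
Let $U_N\subset\bA^N$ be the open set over which the fibers are smooth.

\begin{lemm}
\label{lemm:zero}
The threefold $V_0$ is smooth and stably rational. For every $g\in U_N$ we have $\Br(V_g)=0$.
\end{lemm}

\begin{proof}
The curve $F_0=0$ is the fiber product of the maps $x\mapsto x^3-3x$ and $t\mapsto h(t)=(1-t^{2m})/(1+t^{2m})$. Their branch loci, $\{\pm2,\infty\}$ and $\{\pm1\}$, are disjoint, so the curve is smooth. It is transverse to the lines $x=\pm2y$, because $h$ is unramified over $\pm2$. Thus $V_0$ is smooth. It is stably rational by \eqref{eqn:symbol} and Proposition~\ref{prop:surface}, applied over $\bC(t)$ with $q=1$ and $\lambda=1+t^{2m}$.

The Brauer group of a smooth projective unirational variety is the torsion subgroup of its third integral cohomology \cite{AM}. This is constant over the connected base $U_N$ and vanishes at $g=0$.
\end{proof}

The threefold $Q_{F_\infty}$ is of the kind found by Artin and Mumford. We verify this by the method of Colliot-Th\'el\`ene and Ojanguren \cite{CTO}, allowing positive characteristic for use in Section~\ref{sect:limit}.

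\begin{lemm}
\label{lemm:AM}
Let $k$ be an algebraically closed field of characteristic different from $2$. The symbol $\beta=(\Delta,t)\in\Br(k(S))$ pulls back to a nonzero unramified class in $\Br(k(Q_{F_\infty}))$.
\end{lemm}

\begin{proof}
Put $e=x^2(t^2+1)+8t$ and $\beta'=(\Delta,e)$. The generic conic has class $(\Delta,te)=\beta+\beta'$, which generates the kernel of $\Br(k(S))\to\Br(k(Q_{F_\infty}))$. In particular, $\beta$ and $\beta'$ have the same pullback.

The residue of $\beta$ along $t=0$ is the nonsquare $\Delta$, so $\beta\neq0$. Let $D\subset S$ be the closure of the curve $e=0$. It is irreducible, with function field $k(t)(\sqrt{t(t^2+1)})$. On $D$ we have $\Delta=-4(t+1)^2/(t^2+1)$. This is not a square in $k(D)$, because neither $t^2+1$ nor $t$ is a square in $k(t)$. So $\beta'$ has nonzero residue along $D$. It follows that $\beta\notin\{0,\beta+\beta'\}$, and the pullback is nonzero.

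Apart from $D$, the only curves along which $\Delta$ or $e$ has odd order are the lines $x=\pm2$. On these lines $e=4(t+1)^2$ is a square. By purity, $\beta'$ extends to $S\setminus D$.

Now take a discrete valuation of $k(Q_{F_\infty})$, trivial on $k$, and let $\zeta\in S$ be its center. If $\zeta\notin D$, then $\beta'$ is unramified at the valuation. If $\zeta$ is the generic point of $D$, then $\Delta$ and $t$ are units, and $\beta$ is unramified. Suppose that $\zeta$ is a closed point of $D$. The curve $D$ meets the lines $x=\pm2$ only where $t=-1$, so at least one of $t$, $\Delta$, $\Delta/x^2$ is a unit at $\zeta$. Its value there lies in $k^*$. By Hensel's lemma it is a square in the completion of $k(Q_{F_\infty})$, and $\beta$ vanishes over this completion.
\end{proof}

\section{Degenerations at infinity}
\label{sect:degen}

We now bound the codimension of relations in both families, beginning with the simpler case.

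\subsection{The conic bundles}

\begin{prop}
\label{prop:conic}
There is no curve in $U_N$ over which all the fibers $V_g$ are stably birational to one another. Consequently, every relation in $U_N\times U_N$ has codimension at least $N$.
\end{prop}

\begin{proof}
Suppose that there is such a curve, which we may take irreducible. Let $g_1$ be a point on it and $\Gamma$ its smooth projective model. The nonconstant map $g\colon\Gamma\dashrightarrow\bA^N$ has a pole at some point $o$. With $s$ a uniformizer at $o$, write $g=s^{-r}g'$, where $r>0$, $g'$ is regular at $o$, and $g'(o)\ne0$. Over a neighborhood of $o$, consider the family of conic bundles $Q_F$ with
\begin{equation}
\label{eqn:limit}
F=s^{2r}(F_0+g^2F_\infty)=s^{2r}F_0+g'^2F_\infty.
\end{equation}
Away from $o$ its fibers are isomorphic to the $V_g$, so its volume at $o$ is $[V_{g_1}]$.

The fiber over $o$ is integral and birational to $Q_{F_\infty}$. This threefold is unirational, and it is not stably rational by Lemma~\ref{lemm:AM}. Lemma~\ref{lemm:survive} now gives $Q_{F_\infty}\approx V_{g_1}$. The unramified Brauer group is a stable birational invariant, so this contradicts Lemmas~\ref{lemm:zero} and~\ref{lemm:AM}.

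It follows that a relation has finite fibers over $U_N$, and so has dimension at most $N$.
\end{proof}

\subsection{The Fano threefolds}

We return to the family $\cX\to W$ and the open set $U\subset W$ of Section~\ref{subsect:fano}. The next statement says that the stable birational types along a hypersurface of $W$ cannot all come from a one-parameter family.

\begin{prop}
\label{prop:divisor}
Let $\cT\to T$ be a smooth projective family over a smooth connected curve. Let $R\subset U\times T$ be an irreducible closed subset such that $\cX_a\approx\cT_c$ for all $(a,c)\in R$. Then the image of $R$ in $U$ has dimension at most $23$.
\end{prop}

\begin{proof}
Suppose not. Replacing $R$ by an irreducible closed subset if necessary, we may assume that its image is dense in a hypersurface $Z\subset W$, defined by an irreducible polynomial $f$.

\emph{Step 1: adding the points at infinity.}
Give weight $1$ to the coefficients of $G$ and weight $2$ to those of $H$. Write $f=f_0+\dots+f_d$, with $f_i$ of weight $i$, $f_d\ne0$, and $d>0$. Let $\widetilde Z\subset\bA^1\times W$ be the hypersurface
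$$
f_d+sf_{d-1}+\dots+s^df_0=0.
$$
The map $(s,G,H)\mapsto(s,s^{-1}G,s^{-2}H)$ identifies its open subset $s\ne0$ with $\bG_m\times Z$. No component of $\widetilde Z$ lies in $s=0$, so $\widetilde Z$ is irreducible. Let $\overline T$ be the smooth compactification of $T$, and let $\widetilde R$ be the closure of $\bG_m\times R$ in $\widetilde Z\times\overline T$. The projection $\widetilde R\to\widetilde Z$ is proper and dominant, hence surjective.

\emph{Step 2: degenerating to a given cubic.}
Let $Y$ be any smooth cubic threefold that is not stably rational, and take $(G_\xi,H_\xi)$ as in Lemma~\ref{lemm:line}. Then $f_d(G_\xi,H_\xi)$ is a binary form in $\xi$ of degree $d>0$, so it vanishes at some $\xi\ne0$. The point $(0,G_\xi,H_\xi)$ lies on $\widetilde Z$, and it lifts to a point $(0,G_\xi,H_\xi,c)$ of $\widetilde R$.

Choose a smooth pointed curve $(\Gamma,o)$ and a morphism $\Gamma\to\widetilde R$ sending $o$ to this point and $\Gamma\setminus\{o\}$ into the dense open subset $\bG_m\times R$. Let $\varphi\colon\Gamma\to\overline T$ be the induced map. Pull back $\cX$ along
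$$
\Gamma\to\widetilde Z\subset\bA^1\times W\to W.
$$
The fiber over $o$ is integral and birational to $Y$, hence unirational. By \eqref{eqn:scale}, the fiber over any other point $p$ is smooth and stably birational to $\cT_{\varphi(p)}$. Lemma~\ref{lemm:survive} shows that $[Y]$ has positive coefficient in $\Vol_o(\varphi^*\cT)$.

If $c\in T$, this volume is $[\cT_c]$. Otherwise $\varphi$ is nonconstant and the volume is $\Vol_c(\cT)$. Let $E_1,\dots,E_r$ be smooth projective varieties representing the classes that occur in $\Vol_c(\cT)$ for the finitely many $c\in\overline T\setminus T$. They do not depend on $Y$. We have shown that $Y$ is stably birational to a fiber of $\cT$ or to one of the $E_i$.

\emph{Step 3: counting parameters.}
Let $k\subset\bC$ be a countable algebraically closed field of definition for $\cT\to T$, for the $E_i$, and for the countably many subvarieties excluded in Theorem~\ref{theo:cubic}. Take for $Y$ a cubic whose $35$ coefficients are algebraically independent over $k$. It is not stably rational. By Step~2, it is stably birational to a smooth projective variety defined over an algebraically closed field $k'\supset k$ with $\trdeg_kk'\le1$.

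By Lemma~\ref{lemm:spread}, applied over $k'$, the smooth cubics stably birational to $Y$ include a subvariety of dimension at least $34$ in the space of cubic forms. By Theorem~\ref{theo:cubic}, they form a single $\mathrm{GL}_5$-orbit, of dimension at most $25$. This is a contradiction.
\end{proof}

Taking $\cT$ constant, we obtain:

\begin{coro}
\label{coro:codim}
A subvariety of $U$ over which all fibers are stably birational to one another has codimension at least $2$. In particular, the stably rational locus in $U$ is a countable union of closed subsets of codimension at least $2$. \qed
\end{coro}

\begin{prop}
\label{prop:fano}
Every relation in $U\times U$ has codimension at least $3$.
\end{prop}

\begin{proof}
Suppose that $R$ is a relation of dimension at least $48$. By Corollary~\ref{coro:codim}, the fibers of the second projection $R\to U$ have dimension at most $23$. So this projection is dominant, and all its nonempty fibers have dimension $23$. Let $U'\subset U$ be a dense open subset contained in its image.

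By the same corollary, there is a point $a_1\in U'$ such that $\cX_{a_1}$ is not stably rational. Let $a_0$ be as in Lemma~\ref{lemm:center}, and let $T$ be the intersection of $U$ with the line through $a_0$ and $a_1$. Since $T$ meets $U'$, the set $R\cap(U\times T)$ has an irreducible component $R_T$ of dimension $24$.

Apply Proposition~\ref{prop:divisor} with $\cT=\cX|_T$. The image of $R_T$ in the first factor has dimension at most $23$, so some fiber of $R_T\to U$ is infinite. As $R_T$ is closed in $U\times T$, it contains $\{a\}\times T$ for some $a\in U$. Hence $\cX_{a_0}\approx\cX_a\approx\cX_{a_1}$, contrary to the choice of $a_1$.
\end{proof}

\section{Proofs of Theorems~\ref{theo:fano} and~\ref{theo:any}}
\label{sect:proof}

\begin{proof}[Proof of Theorem~\ref{theo:fano}]
Take the family of Fano threefolds \eqref{eqn:fano} over $U$, and translate the rational point $a_0$ of Lemma~\ref{lemm:center} to the origin. By Proposition~\ref{prop:fano}, we may apply Proposition~\ref{prop:slice} with $n=1$. Put $B=\gamma^{-1}(U)$ and let $\cV\to B$ be the pullback of $\cX$.
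\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:any}]
Take the family \eqref{eqn:second} over $U_N$, with $N=2n+1$. Its fibers are unirational, and the fiber over $0$ is stably rational by Lemma~\ref{lemm:zero}. By Proposition~\ref{prop:conic}, we may apply Proposition~\ref{prop:slice}. Put $B=\gamma^{-1}(U_N)$ and pull back.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:closed}]
Generators of the ideal of $Z$ define a morphism $f\colon T\to\bA^n$ with $f^{-1}(0)=Z$. Pull back the family of Theorem~\ref{theo:any} to $f^{-1}(B)$.
\end{proof}

\begin{exam}
One transcendental constant suffices to isolate the stably rational fiber. Take $N=2$ and $g=b(t_0+\pi t_1)$ in \eqref{eqn:second}, so that the family is
$$
(x+2y)u^2-(x-2y)v^2=\bigl(F_0+b^2(t_0+\pi t_1)^2F_\infty\bigr)z^2 .
$$
The fiber over $b=0$ is smooth and stably rational. If $b\ne0$, then one of $b$ and $b\pi$ is transcendental, and the $\Qbar$-closure of $g$ has positive dimension. By Lemma~\ref{lemm:spread} and Proposition~\ref{prop:conic}, no other smooth fiber is stably rational.
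\end{exam}

\section{Limitations of the method}
\label{sect:limit}

The families in Theorems~\ref{theo:fano} and~\ref{theo:any} are defined over transcendental extensions of $\bQ$. We have not been able to construct a family over a curve, defined over $\Qbar$, with exactly one stably rational complex fiber. Reduction modulo primes, in the manner of \cite{CTP} and \cite{Totaro}, gives a partial result.

\begin{prop}
\label{prop:integral}
If $g\in U_N$ and $V_g$ is stably rational, then all coefficients of $g$ are integral over $\bZ[1/2]$.
\end{prop}

\begin{proof}
We use the following case of \cite[Prop.~3.1 and Thm.~9.2]{SchSlopes}. Suppose that a smooth projective variety has a flat projective model over a discrete valuation ring of residue characteristic different from $2$, with integral geometric special fiber $Y$. Suppose that $Y$ maps onto a surface $S$, with generic fiber a smooth conic, and that some $2$-torsion Brauer class of the function field of $S$ has nonzero unramified pullback to the function field of $Y$. Then the variety is not geometrically stably rational.

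Assume that some coefficient of $g$ is not integral over $\bZ[1/2]$. The field generated by the coefficients then has a discrete valuation, of residue characteristic different from $2$, that is negative on this coefficient. Let $s$ be a uniformizer and write $g=s^{-r}g'$, where $r>0$ and $g'$ is integral with nonzero reduction. Equation \eqref{eqn:limit} defines a flat projective model of $V_g$. Its geometric special fiber is integral and has the same generic conic as $Q_{F_\infty}$. Lemma~\ref{lemm:AM} provides the required class.
\end{proof}

For example, take $N=1$ and $g=b^2/(b^4+b^2+1)$. When $b$ is a nonzero rational number, the denominator of $g$ is odd and greater than $1$. We obtain a smooth family over an open subset of $\bA^1_\bQ$ in which $b=0$ is the only rational or transcendental parameter with geometrically stably rational fiber. Proposition~\ref{prop:integral} leaves infinitely many algebraic parameters undecided.

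We also do not know whether the fibers in Theorem~\ref{theo:fano} can be cubic threefolds. Our approach would require that no hypersurface in the space of cubic forms consist of stably rational cubics. Singular cubics are of no use in Lemma~\ref{lemm:survive}, since those that are unirational are rational. Finally, our special fibers are only shown to be stably rational, so we do not decide whether rationality is a deformation invariant of smooth projective threefolds.

\end{document}
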